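\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{setup}[subsubsection]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ag}{\mathsf{A}}
\newcommand{\shS}{\mathscr{S}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\der}{\mathrm{der}}
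\newcommand{\ad}{\mathrm{ad}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\dv}{div}

\title{Just-likely intersections of curves and divisors in every Newton stratum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a curve with big monodromy in the special fiber of a simple Shimura variety of Hodge type at a hyperspecial prime $p>2$, and let $Y$ be an arbitrary divisor. We prove that infinitely many points of $C$ are isogenous to points of $Y$ as soon as $Y$ meets the generic Newton stratum of $C$. For Siegel varieties this condition is also necessary. If $C$ lies in a central leaf and $Y$ is a divisor of that leaf containing no isogenous copy of $C$, then Hecke operators at a single prime suffice, and the number of intersections has the order of magnitude of the degree of the operator.
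\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper asks when a one-parameter family of abelian varieties in characteristic $p>2$ has infinitely many fibers isogenous to points of a given hypersurface of the moduli space. Over $\bC$, intersections with Hecke translates can be found by local analytic arguments; see \cite{TT}. Over $\bF:=\overline{\bF}_p$ no such argument is available. The \emph{just-likely intersection conjecture} (\cite[Conj.~1]{AHS}, \cite[Conj.~5.2]{ST}) predicts that generically ordinary subvarieties $X,Y$ of complementary dimension in a Shimura variety still contain a Zariski dense set of isogenous pairs.

Jiang, Shankar and Yang \cite{JSY} recently went beyond the ordinary locus in the case where $X$ is a curve and $Y$ runs over the special divisors of a GSpin Shimura variety. This case governs Picard rank jumps of K3 surfaces. They found that some Newton strata obstruct such jumps, and they point out that outside the ordinary locus it is unclear what the general statement should be. We settle the question for curves with big monodromy, allowing any divisor, any Newton stratum and any simple Shimura variety of Hodge type.

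\subsection{The obstruction coming from Frobenius}
Let $\Ag_g$ be the moduli space of principally polarized abelian varieties over $\bF$, and let $A/C$ be a family over a smooth connected curve. All but finitely many fibers of $A$ have the generic Newton polygon, and isogenies preserve Newton polygons. So if no point of a hypersurface $Y\subset\Ag_g$ has this polygon, only finitely many fibers are isogenous to points of $Y$. The simplest example is a generically ordinary curve together with the non-ordinary divisor. The almost supersingular exceptional families of \cite{JSY} are of the same kind: their generic Newton stratum meets no special divisor.

\subsection{Statement of results for abelian varieties and K3 surfaces}
Under big monodromy there is no other obstruction.

\begin{theorem}\label{mainSiegel}
Let $A/C$ be a principally polarized abelian scheme of dimension $g$ over a smooth connected curve over $\bF$, whose $\ell$-adic monodromy is Zariski dense in $\mathrm{Sp}_{2g}$. Let $Y\subset\Ag_g$ be a closed subvariety of codimension one. Then infinitely many fibers of $A$ are isogenous to points of $Y$ if and only if some point of $Y$ has the same Newton polygon as the generic fiber of $A$.
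\end{theorem}

The next statement is a case of a consequence of the conjecture highlighted in \cite{AHS}.

\begin{corollary}\label{cor:jac}
In Theorem \ref{mainSiegel}, suppose that $g=4$ and that the generic Newton polygon of $A$ is that of some smooth curve of genus four. Then infinitely many fibers of $A$ are isogenous to Jacobians of smooth curves.
\end{corollary}

For K3 surfaces, we find that the jumps in \cite[Thm.~1.2.1]{JSY} already occur along a very sparse sequence of special divisors $Z(m)$.

\begin{corollary}\label{cor:K3}
Let $L$ be a lattice of signature $(b,2)$, $b\geq 3$, which is self-dual at $p$, and let $C$ be a curve with big monodromy in the associated mod $p$ GSpin Shimura variety. Suppose that $Z(m)$ meets the connected component of the Newton stratum that contains the generic point of $C$. Then for all but finitely many primes $\ell$, the curve $C$ meets $\bigcup_{j\geq0}Z(m\ell^{2j})$ in infinitely many points.
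\end{corollary}

\subsection{General Shimura varieties of Hodge type}
Let $(G,\cD)$ be a Shimura datum of Hodge type with $G^{\ad}$ simple over $\bQ$. Fix a level which is hyperspecial at $p$ and sufficiently small away from $p$. Let $\shS/\bF$ be the special fiber of the integral canonical model, and $\cA/\shS$ the abelian scheme given by a Hodge embedding. Two points are called \emph{isogenous} if the fibers of $\cA$ over them are. An irreducible variety mapping to $\shS$ has \emph{big monodromy} if the $\ell$-adic monodromy of its smooth locus is Zariski dense in $G^{\der}$. This does not depend on $\ell\neq p$.

\begin{theorem}\label{mainNewton}
Let $C\to\shS$ be a curve with big monodromy, and let $Y\subset\shS$ be a divisor which meets the Newton stratum of the generic point of $C$. Then infinitely many points of $C$ are isogenous to points of $Y$.
\end{theorem}

We deduce this from a sharper result inside a central leaf, which is where prime-to-$p$ Hecke orbits live. Let $\sL$ be a connected component of a central leaf, and let $C\to\sL$ be a smooth connected curve, not assumed complete, with function field $E$.

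\begin{definition}
A closed subset $Y\subset\sL$ \emph{contains a copy of $C$} if the geometric generic point of $C$ is isogenous to a point of $Y(\overline E)$.
\end{definition}

If this happens, then all but finitely many points of $C$ are isogenous to points of $Y$, by specialization. For the remaining case, let $\tau$ be a symmetric $\ell$-power Hecke correspondence as in \S\ref{sub:hecke}, of degree $\delta$. All but finitely many primes $\ell$ are allowed. Put
\[
N_n(Y)=\sum_{P\in C(\bF)}\#\bigl(\tau^n(P)\cap Y\bigr),
\]
where the $\delta^n$ points of $\tau^n(P)$ are counted with multiplicity.

\begin{theorem}\label{mainLeaf}
Suppose that $C\to\sL$ has big monodromy, and let $Y\subset\sL$ be a prime divisor containing no copy of $C$.
\begin{enumerate}[label=\upshape(\alph*)]
\item We have $N_n(Y)\asymp\delta^n$ as $n\to\infty$.
\item Infinitely many points of $C$ lie on $\ell$-power Hecke translates of $Y$.
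\item The isogenous pairs are Zariski dense in $C\times Y$.
\end{enumerate}
\end{theorem}

\begin{remark}
When $\sL$ is ordinary, this is the just-likely intersection conjecture for $C$ and $Y$. The monodromy hypothesis cannot simply be dropped, as the examples with real multiplication in \cite[\S1.3]{JSY} show. We do not treat subvarieties $Y$ of higher codimension.
\end{remark}

\subsection{Outline of proof}
The proofs in \cite{CO06,MST1,MST2,JSY} compute a global intersection number and show that the local contributions add up to something smaller. At supersingular points the two sides have the same order of magnitude, and \cite{MST2,JSY} compare the constants through the decay of special endomorphisms. An arbitrary divisor has no moduli interpretation, and we make no attempt to compute these constants. The proof has three parts.

\subsubsection{Heights}
Every non-constant rational function $w$ on $\sL$ has average height bounded away from zero on the Hecke orbit of the generic point of $C$. Indeed, the functions of average height zero form a Hecke-stable field, and monodromy rules out such fields. So it is enough to find a non-constant $w$ whose divisor is supported on Hecke translates of $Y$, and whose height gets no contribution from the places of $E$ outside $C$.

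\subsubsection{Killing the local contributions}
We obtain $w$ by applying a polynomial in $\tau$ to a function $u$ whose divisor is supported on translates of $Y$. At a basic point the Hecke orbit is finite, and the valuations of $u$ are annihilated by a characteristic polynomial. At any other place, the valuations defined by the Hecke orbit converge to Hecke-invariant valuations, so $\tau-\delta$ works. Both arguments need a bound on how closely a Hecke translate of $C$ can approach $Y$.

\subsubsection{Algebraization}
If the translates approached $Y$ too closely, we would obtain in the limit a formal arc in $Y$ carrying the same $p$-divisible group as a formal branch of $C$. We show that every such arc is algebraic and comes from a copy of $C$ in $Y$. This is where $p$-adic monodromy enters.

\subsection{Prior and related work}
The subject begins with pairs of elliptic curves, treated by Chai--Oort \cite{CO06} over function fields and by Charles \cite{Ch18} over number fields. Special divisors in characteristic $p$ are treated in \cite{MST1,MST2,Tay} for ordinary curves, and in \cite{JSY} in every Newton stratum. The last paper also covers some curves whose monodromy is not big; that part is not contained in our results. For non-special divisors, \cite{Asv} treats powers of the modular curve, and \cite{AHS} treats Hilbert modular surfaces at split primes by means of partial Frobenius maps.

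Our algebraization theorem rests on the rigidity theorem of Chai--Oort \cite{CO22} and on the monodromy theorems of D'Addezio \cite{DA23} and D'Addezio--van Hoften \cite{DvH}. The idea of playing these against each other is that of the proof of the Hecke orbit conjecture in \cite{DvH}; see also \cite{Jia} for related algebraization problems. Lam and Shankar \cite{LS} used such tools to prove the ordinary case of Corollary \ref{cor:alg}(a). Lemma \ref{lem:stable} is a variant of a result of Chai \cite{Cha05}. Removing boundary terms by a Hecke polynomial goes back to Manin and Drinfeld, and the maximum principle for atoms of stationary measures goes back to Furstenberg. The limit height of \S\ref{sub:heights} is in the spirit of the globally valued fields of Ben Yaacov and Hrushovski.

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects facts on leaves, Hecke correspondences and monodromy, and states the algebraization theorem. Section \ref{sec:global} reduces all our results to a statement at one place of $E$. Section \ref{sec:localheights} bounds local heights, and Section \ref{sec:local} proves the local statement. Section \ref{sec:alg} proves the algebraization theorem and is independent of Sections \ref{sec:global}--\ref{sec:local}. An index of notations is at the end.

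\section{Preliminaries on Shimura varieties of Hodge type}\label{sec:prelim}

\subsection{Basic setup}\label{sub:setup}
We choose the Hodge embedding $G\subset\mathrm{GSp}(H,\psi)$ so that it gives a finite unramified morphism $\shS\to\Ag_{g,N}$, with $N\geq3$ prime to $p$ \cite{Kis10}. For a point $x$, let $\bX_x$ be $\cA_x[p^\infty]$ with its crystalline tensors. Isomorphisms between such objects are required to preserve the tensors. We use the following facts from \cite{HK,Kim}; see also \cite[\S5]{DvH}.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} Central leaves are smooth and stable under prime-to-$p$ Hecke correspondences. A leaf has dimension zero exactly when its Newton cocharacter is central. A leaf is closed in its Newton stratum. Hence, by \cite{RR}, a point of its closure whose abelian variety has the same Newton polygon lies in the leaf.
\item\label{L2} An isomorphism $\phi:\bX_x\to\bX_y$ between $\bF$-points of a leaf $\sL$ induces, by Serre--Tate theory, an isomorphism of formal neighborhoods $\phi_*:\sL^{/x}\to\sL^{/y}$.
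\item\label{L3} Over the perfection of $\sL$, the isomorphisms with a fixed $\bX_x$ form a torsor under the profinite group $\Aut(\bX_x)$, the Igusa torsor.
\end{enumerate}
Let $S$ be a connected component of $\shS$, and $S^*$ the normalization in $S$ of the minimal compactification of $\Ag_{g,N}$. The Hodge line bundle $\omega$ is ample on $S^*$. A prime-to-$p$ isogeny extends to semi-abelian models and identifies their Hodge bundles \cite{FC}.

\subsection{Hecke correspondences}\label{sub:hecke}
Fix $\ell\neq p$ such that all simple factors of $G^{\ad}_{\bQ_\ell}$ are isotropic. Let $G^+$ be the image of $G^{\mathrm{sc}}(\bQ_\ell)$ in $G(\bQ_\ell)$. It is open in $G^{\der}(\bQ_\ell)$ and generated by unipotent one-parameter subgroups. It has no proper subgroup of finite index and no proper open normal subgroup. We take the level at $\ell$ so small that its intersection $K$ with $G^{\der}(\bQ_\ell)$ lies in $G^+$.

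Let $\wt S$ be a connected component of the tower over $S$ obtained by shrinking the level at $\ell$. Connected components are the same as in characteristic zero \cite{MP}. So, by strong approximation, $G^+$ acts on $\wt S$ on the right and $\wt S\to S$ is a $K$-torsor.

Fix a compact generating set $\Sigma=\Sigma^{-1}=K\Sigma K$ of $G^+$ containing $K$, and put
\[
\tau(x)=\sum_{\gamma\in\Sigma/K}[\wt x\gamma],\qquad \delta=\#(\Sigma/K),
\]
where $\wt x\in\wt S$ lifts $x$. This is a symmetric finite \'etale correspondence $S\leftarrow S_\tau\to S$ which contains the identity. It acts on divisors, and on nonzero rational functions by $(\tau u)(x)=\prod_{y\in\tau(x)}u(y)$. The latter action makes the multiplicative group a $\bZ[\tau]$-module, and $\dv(\tau u)=\tau\dv(u)$.

Let $m_1$ be the Haar measure on $\Sigma$ of total mass one, and $m_n$ its $n$th convolution power. Averaging over $\tau^n(x)$ is the same as integrating over the points $\wt x\gamma$ against $m_n$. These measures describe a symmetric random walk on the infinite set $G^+/K$ which stays put with positive probability. Therefore
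\begin{equation}\label{eq:walk}
\|m_{n+1}-m_n\|\to0,\qquad m_n(B)\to0\quad\text{for every compact }B\subset G^+,
\end{equation}
where $\|\cdot\|$ is the total variation.

The set $|S|$ of all scheme-theoretic points of $S$ is countable. For $s,s'\in|S|$, let $\pi(s,s')$ be the $m_1$-measure of the set of $\gamma$ such that $\wt s\gamma$ lies over $s'$. This defines a Markov chain on $|S|$, whose classes we call \emph{orbits}. Let $\deg s\geq1$ be the $\omega$-degree of the closure of $s$ in $S^*$.

\begin{lemma}\label{lem:markov}
Let $\alpha:|S|\to[0,\infty)$ satisfy $\alpha(s')=\sum_s\alpha(s)\pi(s,s')$, and let $s$ have an infinite orbit. Then infinitely many $s'$ in this orbit satisfy $\alpha(s')/\deg s'\geq\alpha(s)/\deg s$. In particular, if $\alpha$ has finite total mass then $\alpha(s)=0$.
\end{lemma}
\begin{proof}
The two projections of $S_\tau$ induce the same compactification and the same Hodge bundle. So $\deg s\cdot\pi(s,s')=\delta^{-1}\sum\deg s''$, summed over the points $s''\in|S_\tau|$ lying over both $s$ and $s'$. This expression is symmetric in $s$ and $s'$. Hence $f=\alpha/\deg$ satisfies $f(s)=\sum_{s'}\pi(s,s')f(s')$. If the set in the statement were finite, $f$ would attain its maximum on the orbit. It would then be constant there, and the set would be the whole orbit.
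\end{proof}

\subsection{Monodromy}
Let $V\to S$ be a smooth connected variety. It has an $\ell$-adic geometric monodromy group, and also a monodromy group attached to the overconvergent Dieudonn\'e isocrystal of $\cA_V$. Their identity components are semisimple subgroups of $G^{\der}$; see \cite{DA20}. Big monodromy is equivalent to $\pi_1(V)$ having open image in $K$. We will use Kisin's theorem \cite[Cor.~2.3.1]{Kis17}: for a point $x$ of $\shS$ over a finite field, the $\ell$-adic and crystalline Frobenius elements are all geometrically conjugate to one semisimple element $\Fr_x\in G(\bQ)$.

\begin{lemma}\label{lem:mon}
\begin{enumerate}[label=\upshape(\alph*)]
\item If the $\ell$-adic or the overconvergent monodromy group of $V$ contains one geometrically simple factor of $G^{\der}$, then both contain $G^{\der}$.
\item If $V$ maps non-constantly to a central leaf, its monodromy is infinite.
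\item Suppose that $V$ maps to a central leaf and has big monodromy. Let $V\to B$ be a dominant morphism whose general fibers have positive-dimensional image in the leaf. Then the Galois group of a compositum $\bF(V)\overline{\bF(B)}$ has open image in $K$, and some component of some closed fiber has big monodromy.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $G^{\ad}_{\overline\bQ}=\prod_{\sigma\in J}G_\sigma$. The Galois group of $\bQ$ acts transitively on $J$. Descend $V$ to a finite field. By Kisin's theorem, for $I\subset J$ the representation $\bigoplus_{\sigma\in I}\Lie G_\sigma$ gives a compatible system of semisimple lisse sheaves and overconvergent $F$-isocrystals, with coefficients in a Galois number field. The dimension $n(I)$ of its geometric monodromy group does not depend on the place of this field. This follows from \cite[Thm.~1.2.1]{DA20}, since the connected geometric group is the derived group of the connected arithmetic one. Conjugating $I$ and the place simultaneously shows that $n(I)$ is Galois invariant. The monodromy group contains the factor $\sigma$ if and only if $n(J)-n(J\smallsetminus\sigma)=\dim G_\sigma$. This condition depends neither on the place nor on $\sigma$.

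(b) Otherwise there is a smooth curve with trivial monodromy mapping non-constantly to the leaf. By the N\'eron--Ogg--Shafarevich criterion the map extends to a map from the complete curve to $S$. The Newton polygon is constant on it, because the monodromy is trivial. By \ref{L1} the complete curve maps to the leaf, hence to one Ekedahl--Oort stratum of $\Ag_{g,N}$. But these strata are quasi-affine \cite{Oor01}.

(c) After a finite extension of $\bF(B)$, passing to a reduced component and shrinking, we may assume that $V\to B$ is smooth with geometrically connected fibers. The monodromy group of the geometric generic fiber is normal in that of $V$. It is also the monodromy group of a general closed fiber, by the specialization theorem \cite[Thm.~8.18.2]{Kat90}. It is infinite by (b), so it is big by (a).
\end{proof}

\begin{lemma}\label{lem:stable}
\begin{enumerate}[label=\upshape(\alph*)]
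\item Each irreducible component of a $\tau$-stable closed subset of $S$ has finite or big monodromy.
\item A closed point with finite orbit lies in a leaf of dimension zero.
\item If a component $\sL\subset S$ of a leaf has big monodromy, then its preimage $\wt\sL\subset\wt S$ is irreducible and $G^+$-stable.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The group $G^+$ permutes the irreducible components of the preimage in $\wt S$, and these form finitely many $K$-orbits. The stabilizer of a component meets $K$ in its monodromy group, so it has a semisimple Lie algebra $\mathfrak h\subset\mathfrak g=\Lie G^{\der}_{\bQ_\ell}$. The Killing form of $\mathfrak g$ is nondegenerate on $\mathfrak h$. The orthogonal projectors onto the various $\mathfrak h$ form a compact $G^+$-stable subset of $\End(\mathfrak g)$. A bounded orbit of a unipotent one-parameter group is a point, so each $\mathfrak h$ is an ideal. Now apply Lemma \ref{lem:mon}(a).

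(b) The stabilizer of a lift $\wt x$ is a cocompact lattice in $G^+$, so it is Zariski dense in $G^{\der}$ by the Borel density theorem. It consists of self-quasi-isogenies of $\cA_x$, which commute with $\Fr_x$ over a large finite field. So $\Fr_x$ is central, and so is the Newton cocharacter.

(c) The preimage of the whole leaf is $G^+$-stable. Only finitely many of its components have an open stabilizer, so $G^+$ fixes each of them. The components over $\sL$ are among these, and $K$ permutes them transitively.
\end{proof}

\subsection{Serre--Tate arcs}\label{sub:arcs}

\begin{setup}\label{setup}
From now on $C\to\sL\subset S$ is a smooth connected curve with big monodromy in a component of a leaf. Let $\overline C$ be its smooth compactification, $\eta\in\sL(E)$ its generic point, and $\wt\eta\in\wt\sL(\overline E)$ a lift. For $\gamma\in G^+$ let $z_\gamma\in\sL(E^{\mathrm{sep}})$ be the image of $\wt\eta\gamma$. Put $O=\{z_\gamma:\gamma\in G^+\}$.
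\end{setup}

Let $\cI$ be the perfect scheme of triples $s=(x,y,\phi)$ with $x\in C$, $y\in\sL$ and $\phi:\bX_x\xrightarrow{\sim}\bX_y$. By \ref{L3} it is a profinite \'etale cover of the perfection of $C\times\sL$. In particular it is integral over $C\times\sL$.

Work on an open subset of $C$ with an \'etale coordinate $t$. For a perfect ring $R$ and $s\in\cI(R)$, let $x_\eps\in C(R[\![\eps]\!])$ be the deformation of $x$ with $t(x_\eps)=t(x)+\eps$. By the Serre--Tate theorem, $y$ has a unique deformation $y_\eps$ in $\Ag_{g,N}$ such that $\phi$ extends to an isomorphism $\phi_\eps$ of the $p$-divisible groups at $x_\eps$ and $y_\eps$. For $R=\bF$ we have $y_\eps=\phi_*(x_\eps)\in\sL(\bF[\![\eps]\!])$ by \ref{L2}. Since $\cI$ is reduced with dense $\bF$-points and $\sL\to\Ag_{g,N}$ is unramified, $y_\eps$ lies in $\sL(R[\![\eps]\!])$ in general. We call $(x_\eps,y_\eps)$ the \emph{arc} of $s$.

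If $f$ is a function on an open subset of $\sL$, then $f(y_\eps)=\sum_jf_j(s)\eps^j$, with $f_j$ regular on the corresponding open subset of $\cI$. So for $Y\subset\sL$ closed,
\[
W_Y=\{s\in\cI: y_\eps\text{ lies in }Y\}
\]
is closed. It does not depend on $t$.

The $\ell$-power quasi-isogeny between $\cA_\eta$ and $\cA_z$, for $z\in O$, gives a point $s_z=(\eta,z,\phi)\in\cI(\overline E)$. Let $\theta=\sum_j\eps^j\partial^{[j]}:E^{\mathrm{sep}}\to E^{\mathrm{sep}}[\![\eps]\!]$ be the Taylor homomorphism, with $\theta(t)=t+\eps$. Applying $\theta$ to the quasi-isogeny shows that the arc of $s_z$ is $(\theta\eta,\theta z)$. Thus
\begin{equation}\label{eq:taylor}
f_j(s_z)=\partial^{[j]}\bigl(f(z)\bigr).
\end{equation}
In the same way, every formal branch of a Hecke translate of $C$ is the arc $y_\eps$ of an $\bF$-point of $\cI$.

The following theorem is proved in Section \ref{sec:alg}.

\begin{theorem}[Algebraization]\label{thm:alg}
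Let $Y\subsetneq\sL$ be closed. The image of $W_Y$ in $C\times Y$ is a finite union of curves dominating $C$. At the geometric generic point $(x,y)$ of each of them, $\cA_x$ is isogenous to $\cA_y$.
\end{theorem}

\begin{corollary}\label{cor:alg}
Let $Y\subsetneq\sL$ be closed and non-empty.
\begin{enumerate}[label=\upshape(\alph*)]
\item The set $\{\gamma\in G^+:z_\gamma\in Y\}$ is compact.
\item If $Y$ contains no copy of $C$, then $W_Y=\varnothing$, and the order of contact with $Y$ of the formal branches of Hecke translates of $C$ is bounded.
\item The set $Y$ is not $\tau$-stable.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) If $z\in O\cap Y$, then $s_z\in W_Y$ by \eqref{eq:taylor}. So $O\cap Y$ is finite. An element of $G^+$ fixing $\wt\eta$ is a self-quasi-isogeny of $\cA_{\overline\eta}$. It commutes with an open subgroup of $K$, so it lies in the finite center. Hence $\gamma K\mapsto z_\gamma$ has finite fibers.

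(b) The first claim is immediate. The loci in $\cI$ where the contact is at least $j$ are closed and decreasing, with intersection $W_Y$. As $\cI$ is quasi-compact, one of them is empty.

(c) Suppose that it is. Since $\dim\sL>0$, Lemma \ref{lem:stable}(b) shows that $Y$ has a component of positive dimension. This has big monodromy, by Lemmas \ref{lem:mon}(b) and \ref{lem:stable}(a). By the Lefschetz theorem of \cite{Kat99} it contains a curve with big monodromy. All Hecke translates of this curve lie in $Y$, contradicting (a) for that curve.
\end{proof}

\section{Arithmetic intersection theory}\label{sec:global}

In this section we deduce the results of the introduction from Theorem \ref{thm:local}, which concerns one place of $E$ at a time.

\subsection{Heights on a Hecke orbit}\label{sub:heights}
Let $h$ be the Weil height on $\overline E$, normalized so that $h(a)$ is the degree of the polar divisor for $a\in E$. All points of $O$ have the same $\omega$-height, namely $h_C:=\deg(\omega|_{\overline C})>0$.

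Let $F$ be the function field of $\wt\sL$. For $f\in F$, the value $f(\wt\eta\gamma)$ is defined for $\gamma$ outside a compact set, by Corollary \ref{cor:alg}(a). We set it equal to $0$ where it is undefined. By \eqref{eq:walk}, compact sets play no role in what follows. Put
\[
h_n(f)=\int h\bigl(f(\wt\eta\gamma)\bigr)\,dm_n(\gamma).
\]
Writing $f$ as a quotient of two sections of $\omega^e$ at some finite level, we see that the integrand is at most $eh_C$ outside a compact set. So it is bounded.

\begin{proposition}\label{prop:height}
If $w\in\bF(\sL)$ is non-constant, then $\liminf_n h_n(w)>0$.
\end{proposition}
\begin{proof}
Suppose that $h_n(w)\to0$ along some subsequence. Let $F^0$ be the set of $f\in F$ with $h_n(f)\to0$ along this subsequence. The height of a sum, product or quotient is at most the sum of the heights. The height of a root of a monic polynomial is at most the sum of the heights of the coefficients. So $F^0$ is a subfield which is algebraically closed in $F$.

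The field $F^0$ is $G^+$-stable. Indeed, let $f\in F^0$ be fixed by an open subgroup $K'\subset K$, let $\gamma_0\in\Sigma^j$, and put $f'(x)=f(x\gamma_0)$. Then
\[
m_j(\gamma_0K')\,h_n(f')\leq h_{n+j}(f)=h_n(f)+o(1)
\]
by \eqref{eq:walk}, and $m_j(\gamma_0K')>0$.

If sections $s_0,\dots,s_r$ generate $\omega^e$ on $S^*$ and $s_0|_{\sL}\neq0$, then $eh_C\leq\sum_ih_n(s_i/s_0)+o(1)$. So $F^0\neq F$. Being $K$-stable, $F^0$ is algebraic over $F^0\cap\bF(\sL)$. The latter is therefore the function field of a variety $B$ with $\dim B<\dim\sL$. By Lemma \ref{lem:mon}(c), an open subgroup of $K$ fixes every element of $F$ which is algebraic over $\bF(B)$. So the kernel of the action of $G^+$ on $F^0$ is open and normal, hence equal to $G^+$. Thus $w$ is $G^+$-invariant. The closure of a non-empty level set of $w$ now contradicts Corollary \ref{cor:alg}(c).
\end{proof}

\subsection{Reduction to a local statement}
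For $P\in\overline C(\bF)$, fix an extension $v_P$ to $\overline E$ of the normalized valuation at $P$.

\begin{theorem}\label{thm:local}
Assume $\dim\sL\geq2$. Let $Y\subset\sL$ be a divisor containing no copy of $C$, let $u$ be a unit on $\sL\smallsetminus Y$, and let $P\in\overline C(\bF)$. There is a nonzero polynomial $R_P\in\bZ[T]$ such that $w=R_P(\tau)u$ satisfies
\begin{equation}\label{eq:local}
\int\bigl|v_P(w(z_\gamma))\bigr|\,dm_n(\gamma)\to0 .
\end{equation}
\end{theorem}

The divisors $\tau^jY$ also contain no copy of $C$. So $w(z_\gamma)$ is defined and nonzero for all $\gamma$. If \eqref{eq:local} holds for $w$, it holds for $\tau w$ by the triangle inequality. Hence $R_P$ may be replaced by any multiple.

We also need an upper bound. Let $B$ be a constructible subset of some $\tau^jY$. Each $z_\gamma$ extends to a morphism $C_\gamma\to\sL$ from a connected finite \'etale cover of $C$. Let $a_B(\gamma)$ be the number of points of $C_\gamma$ mapping to $B$, divided by $[C_\gamma:C]$. It is finite, and $\delta^{-n}N_n(B)=\int a_B\,dm_n$. Suppose that a section of $\omega^e$ on $S^*$ vanishes on $B$ but not on $\sL$. Then $a_B\leq eh_C$ outside a compact set. Hence $a_B$ is bounded, and
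\begin{equation}\label{eq:upper}
\limsup_n\delta^{-n}N_n(B)\leq eh_C .
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainLeaf}\textup{(a)} and \textup{(b)} assuming Theorem \ref{thm:local}]
Part (b) follows by applying (a) to the dense open subsets of $C$. The upper bound in (a) is \eqref{eq:upper}.

If $\dim\sL=1$, then $Y$ is a point with infinite orbit and the image of $C$ is cofinite in $\sL$. A symmetric random walk on an infinite set leaves every finite subset in probability. So all but $o(\delta^n)$ points of $\tau^nY$ lie in the image of $C$, and (a) follows.

Assume $\dim\sL\geq2$. The class group of a smooth variety over a finite field is finitely generated \cite{Kah}, and the divisors $\tau^jY$ are all defined over one finite field. So $R_0(\tau)Y=\dv(u)$ for some nonzero $R_0\in\bZ[T]$ and some $u\in\bF(\sL)^\times$. Apply Theorem \ref{thm:local} to $u$ at each $P\in\overline C\smallsetminus C$, and put
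\[
R=\prod_{P\in\overline C\smallsetminus C}R_P,\qquad w=R(\tau)u,\qquad RR_0=\sum_{j=0}^kq_jT^j\quad(q_k\neq0).
\]
The supports of the divisors $\tau^jY$ increase with $j$, strictly so by Corollary \ref{cor:alg}(c). Hence $\dv(w)=\sum q_j\tau^jY$ is nonzero, and $w$ is non-constant.

Let $I_n=\sum_{P\in C}i_P(C\cdot\tau^nY)$. This is non-decreasing in $n$. The zero-cycle $\tau^n(\eta)$ is Galois stable, so
\[
h_n(w)=\sum_{P\in\overline C}\int\max\{0,-v_P(w(z_\gamma))\}\,dm_n(\gamma).
\]
The places outside $C$ contribute $o(1)$. At a place in $C$, the integrand is at most the local intersection number of $z_\gamma$ with $\sum|q_j|\tau^jY$. By the projection formula and the symmetry of $\tau$,
\[
h_n(w)\leq o(1)+\delta^{-n}\sum_j|q_j|\,I_{n+j}\leq o(1)+\Bigl(\sum_j|q_j|\Bigr)\delta^{-n}I_{n+k}.
\]
Proposition \ref{prop:height} now gives $I_n\gg\delta^n$. Finally $I_n\ll N_n(Y)$ by Corollary \ref{cor:alg}(b).
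\end{proof}

\subsection{Density of isogenous pairs}

\begin{lemma}\label{lem:codim2}
In the setting of Theorem \ref{mainLeaf}, we have $N_n(Y')=o(\delta^n)$ for every closed $Y'\subsetneq Y$.
\end{lemma}
\begin{proof}
Fix a non-principal ultrafilter. For constructible $B\subset\tau^jY$, let $\alpha(B)$ be the limit of $\delta^{-n}N_n(B)$ along it. The function $\alpha$ is finitely additive. Since the constructible topology is compact, $\alpha$ extends to a measure on the countable set of points of $\bigcup_j\tau^jY$. We extend it by zero to $|S|$. The function $\pi(\cdot,B)$ is constructible, and
\[
N_{n+1}(B)=\delta\sum_{P\in C(\bF)}\ \sum_{y\in\tau^n(P)}\pi(y,B).
\]
By \eqref{eq:walk} and the boundedness of $a_B$, we get $\alpha(B)=\sum_s\alpha(s)\pi(s,B)$. So Lemma \ref{lem:markov} applies to $\alpha$.

It suffices to show that $\alpha(s)=0$ if $s$ has codimension at least two in $\sL$. The orbit of $s$ is infinite by Corollary \ref{cor:alg}(c). So it has finite subsets of arbitrarily large total degree $\Delta$ whose closure $B$ satisfies $\alpha(B)\geq\Delta\,\alpha(s)/\deg s$. Fix a projective embedding of $S^*$ by a power of $\omega$. The Hilbert function of $B$ in degree $r$ is $O(\Delta r^{\dim\sL-2})$, uniformly in $B$ \cite{Chd}. That of $\sL$ is $\gg r^{\dim\sL}$. So a form of degree $O(\Delta^{1/2})$ vanishes on $B$ and not on $\sL$. By \eqref{eq:upper} we have $\alpha(B)=O(\Delta^{1/2})$, and so $\alpha(s)=0$.
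\end{proof}

\begin{proof}[Proof of Theorem \ref{mainLeaf}\textup{(c)}]
We use Frobenius on one factor, as in \cite{AHS}. Descend everything to $\bF_q$, and let $\Fr$ be the $q$-power Frobenius of $C$. The homeomorphism $\Fr\times1$ of $C\times Y$ preserves the set of isogenous pairs, so it permutes the components of its closure. Suppose that this closure is not everything. A component dominating $Y$ gives a point of $C(\overline{\bF(Y)})$ which is periodic under $\Fr$. So it has the form $\{P\}\times Y$. Remove these finitely many $P$ from $C$. Then all isogenous pairs lie in $C\times Y'$ for some closed $Y'\subsetneq Y$, so $N_n(Y)=N_n(Y')$. This contradicts part (a) and Lemma \ref{lem:codim2}.
\end{proof}

\subsection{The remaining results of the introduction}

\begin{proof}[Proof of Theorems \ref{mainNewton} and \ref{mainSiegel}]
We may shrink the level, and replace $C$ by any curve dominating it. Let $y\in Y(\bF)$ lie in the generic Newton stratum of $C$, and let $\sL$ be the component through $y$ of its leaf. By the product formula for Newton strata \cite{Oor04,HK}, the geometric generic point of $C$ is isogenous to an $\overline E$-point of this leaf. Prime-to-$p$ Hecke operators act transitively on the components of the leaf \cite[Thm.~I]{DvH}. So we may assume that $C$ maps to $\sL$. It still has big monodromy.

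If $\sL\subset Y$ there is nothing to prove. Otherwise $Y\cap\sL$ is a non-empty divisor in $\sL$, because $\shS$ is smooth. A component of it through $y$ either contains a copy of $C$ or is covered by Theorem \ref{mainLeaf}. This proves Theorem \ref{mainNewton}. Theorem \ref{mainSiegel} is the case $G=\mathrm{GSp}_{2g}$, together with the observation in \S1.1.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jac}]
In the proof above, take for $Y$ the closure of the Torelli locus and for $y$ the Jacobian of a smooth curve. Such Jacobians form an open subset of $Y$, whose complement consists of products. Suppose that the geometric generic fiber of $A$ is isogenous to a point of $Y$. That point is simple, so it lies in the open subset, and we specialize. Otherwise apply Theorem \ref{mainLeaf}(c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:K3}]
The supersingular locus has finite monodromy, and the connected components of the other Newton strata are components of leaves \cite{SZ}. At an $\overline E$-point of $Z(m)$ the connected monodromy group fixes a special endomorphism, so it has dimension less than $\dim G^{\der}$. Hence $Z(m)\cap\sL$ is a divisor containing no copy of $C$. Its $\ell$-power Hecke translates lie in $\bigcup_jZ(m\ell^{2j})$. Apply Theorem \ref{mainLeaf}(b), after shrinking the level.
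\end{proof}

\section{Local heights of Hecke translates}\label{sec:localheights}

Throughout Sections \ref{sec:localheights} and \ref{sec:local} we fix $P\in\overline C(\bF)$ and a uniformizer $t\in E$ at $P$. Let $(\Omega,v)$ be an algebraic closure of $\bF(\!(t)\!)$, with an embedding $\overline E\to\Omega$ inducing $v_P$. We view $O$ as a subset of $\sL(\Omega)$.

Let $\overline S$ be the normalization in $S$ of a smooth projective toroidal compactification of $\Ag_{g,N}$ \cite{FC}, and let $D$ be the pullback of the boundary divisor. Then $S=\overline S\smallsetminus D$, and $\cA$ extends to a semi-abelian scheme over $\overline S$. Let $\overline S^{\an}$ be the Berkovich space for the trivial valuation on $\bF$. Its points $\xi$ are the points of $\overline S$ equipped with a real valuation $v_\xi$ of the residue field which is trivial on $\bF$. Each $\xi$ has a center in $\overline S$, and each $\Omega$-point of $\overline S$ defines a point of $\overline S^{\an}$. For a closed subscheme $Z\subset\overline S$, the \emph{local height} is
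\[
\lambda_Z(\xi)=\min_iv_\xi(f_i)\in[0,\infty],
\]
where the $f_i$ generate the ideal of $Z$ at the center of $\xi$. It is continuous. Let $\overline\sL$ be the closure of $\sL$ in $\overline S$. If $w$ is a unit on $\overline\sL\smallsetminus Z$, the Nullstellensatz gives a constant $c$ with
\begin{equation}\label{eq:null}
|v_\xi(w)|\leq c\,\lambda_Z(\xi)\qquad\text{on }(\overline\sL\smallsetminus Z)^{\an}.
\end{equation}

\subsection{The distance to a divisor}

\begin{proposition}\label{prop:liouville}
Let $Y\subset\sL$ be a divisor containing no copy of $C$, and put $Z=\overline\sL\smallsetminus(\sL\smallsetminus Y)$. There is a constant $c$ such that $\lambda_Z(z)\leq c\,(1+\lambda_D(z))$ for all $z\in O$.
\end{proposition}
\begin{proof}
Shrink $C$ so that $t$ is an \'etale coordinate on it. Since $N\geq3$, the abelian variety $\cA_\eta$ is semistable at $P$, and its $\ell$-power torsion is tamely ramified. So each $z\in O$ is defined over a field $\bF(\!(t^{1/e})\!)$ with $p\nmid e$. On such a field $\partial^{[j]}t^r=\binom rjt^{r-j}$, and hence
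\begin{equation}\label{eq:tame}
v(\partial^{[j]}a)\geq v(a)-j .
\end{equation}

Suppose that there are $z_i\in O$ with $\lambda_Z(z_i)/b_i\to\infty$, where $b_i=1+\lambda_D(z_i)$. Let $\Omega^*$ be an ultrapower of $\Omega$ along a non-principal ultrafilter on the indices $i$. With limits taken along the ultrafilter, put
\[
\cO^*=\{(a_i):\lim v(a_i)/b_i>-\infty\},\qquad\mathfrak m^*=\{(a_i):\lim v(a_i)/b_i=+\infty\}.
\]
Then $\cO^*$ is a valuation ring of $\Omega^*$ with maximal ideal $\mathfrak m^*$. It contains the diagonal copy of $\Omega$, and also the ultrapower of the valuation ring $\cO_\Omega$. Its residue field $\kappa$ is algebraically closed. The $z_i$ define a point $z^*\in\overline\sL(\cO^*)$. By the choice of $b_i$, its reduction $y\in\overline\sL(\kappa)$ lies in $Z$ and not in $D$.

We first show that $y\in\sL$. An $\ell$-power isogeny $\cA_\eta\to\cA_{z_i}$ extends to the semi-abelian models over $\cO_\Omega$, and induces an isomorphism of their formal groups. So for each $r$ the kernels of the $r$th power of Frobenius, which are finite and flat over $\cO_\Omega$, are isomorphic. Passing to the ultrapower and then to $\kappa$, we find that $\cA_y$ and $\cA_\eta\otimes\kappa$ have isomorphic Frobenius kernels for all $r$. Their connected $p$-divisible groups thus have isomorphic truncations of every level, and so are isomorphic \cite[Cor.~1.7]{Oor04}. The Newton polygons therefore agree, and $y\in\sL$ by \ref{L1}. As $y\in Z$, we get $y\in Y$.

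The points $s_{z_i}\in\cI(\Omega)$ define a point $s^*\in\cI(\Omega^*)$ over $(\eta,z^*)\in(C\times\sL)(\cO^*)$. Since $\cI$ is integral over $C\times\sL$, we have $s^*\in\cI(\cO^*)$. Let $f$ be a local equation of $Y$ at $y$, so that $f(z^*)\in\mathfrak m^*$. By \eqref{eq:taylor} and \eqref{eq:tame},
\[
v(f_j(s_{z_i}))\geq v(f(z_i))-j .
\]
Hence $f_j(s^*)\in\mathfrak m^*$ for all $j$. So the reduction of $s^*$ lies in $W_Y$, contradicting Corollary \ref{cor:alg}(b).
\end{proof}

\subsection{Boundary points}
If $\cA_\eta$ has good reduction at $P$, then $\lambda_D=0$ on $O$. In general $\lambda_D$ is unbounded on $O$, but it is small on average.

\begin{proposition}\label{prop:cusp}
If $\dim S\geq2$, then $\int\lambda_D(z_\gamma)\,dm_n(\gamma)\to0$.
\end{proposition}
\begin{proof}
For a lattice $\Lambda$ and a positive semi-definite form $q$ on it, let $\rho(\Lambda,q)$ be the infimum of the $r$ such that $\{x\in\Lambda:q(x)\leq r\}$ spans $\Lambda_\bQ$. It is monotone and homogeneous in $q$.

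Assume that $P$ is a place of bad reduction. By \cite{FC}, the monodromy pairing of $\cA_z$, for $z\in O$, has the form $\sum a_iQ_i$. Here the $Q_i$ are the integral generators of a cone of the chosen fan, $a_i\geq0$, and $\sum a_i=\lambda_D(z)$. The invariant $\rho$ of this pairing is at least $\max a_i$.

By \cite[Thm.~4.1.5]{MP}, the degenerations of $\cA$, with their prime-to-$p$ level structures, are described by rational boundary components just as over $\bC$. This gives the following data: an element $a\in G(\mathbb A_f)$, a component $\cD^+$ of $\cD$, and a nilpotent $\mathsf n\in\Lie G$ in the cone of a rational boundary component of $\cD^+$. Put $\Lambda_\gamma=H\cap a\gamma H_{\widehat\bZ}$, and scale $\psi$ so that these lattices are self-dual. Then the monodromy pairing of $\cA_{z_\gamma}$ is induced by the semi-definite form $Q(x)=\pm\psi(x,\mathsf nx)$ on $\Lambda_\gamma$. Hence
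\[
\lambda_D(z_\gamma)\ll\rho(\Lambda_\gamma,Q).
\]
The right side no longer involves $p$, and we estimate it over $\bC$.

For $\mathsf h\in\cD^+$ let $q_{\mathsf h}$ be the Hodge form on $H_{\mathbb R}$. The points $[\mathsf h,a\gamma]$ lie in one component $M$ of the complex Shimura variety, and $\Phi([\mathsf h,a\gamma])=\rho(\Lambda_\gamma,q_{\mathsf h})$ is a function on $M$. Give $M$ its invariant probability measure.

We claim that $\Phi\in L^1(M)$. Let $w_1,\dots,w_r$ be the cocharacters of $G^{\der}$ splitting the weight filtrations of the standard rational boundary components. Each has weights in $\{-1,0,1\}$ on $H$ and in $\{-2,\dots,2\}$ on $\Lie G$. A Siegel set is parametrized by a compact set and by the elements $\prod w_j(t_j)$ with $t_j\gg1$. On it $\Phi\ll\prod t_j^2$, and the measure is $\prod t_j^{-e_j}\,dt_j/t_j$. Here $e_j=\dim\mathfrak g_1+2\dim\mathfrak g_2$ for the grading defined by $w_j$, and $\mathfrak g_2\neq0$. So $e_j\geq3$, unless a parabolic subgroup has a one-dimensional unipotent radical. That would force $G^{\ad}=\mathrm{PGL}_2$ and $\dim S=1$. This proves the claim.

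The operator $\tau/\delta$ on $L^2(M)$ is a self-adjoint contraction, and $-1$ is not in its spectrum. By strong approximation, its fixed vectors are the constants. So $(\tau/\delta)^n$ converges strongly to the mean value in $L^2(M)$, and hence also in $L^1(M)$.

Let $b>0$. Along the orbit $\exp(ib\mathsf n)\mathsf h_0\in\cD^+$, the imaginary part of the period matrix grows by $bQ$. So there is a non-empty relatively compact open $B\subset\cD^+$ with $q_{\mathsf h}\geq bQ$ for all $\mathsf h\in B$. Then
\[
b\int\rho(\Lambda_\gamma,Q)\,dm_n(\gamma)\leq\frac1{\mathrm{vol}\,B}\int_B\bigl((\tau/\delta)^n\Phi\bigr)([\mathsf h,a])\,d\mathsf h\longrightarrow\int_M\Phi .
\]
As $b$ is arbitrary, the proposition follows.
\end{proof}

\section{The local contribution at a place}\label{sec:local}

We now prove Theorem \ref{thm:local}, keeping its notation.

\subsection{Basic points}
Suppose first that $\cA_\eta$ has good reduction at $P$, and that the reduction $x\in S(\bF)$ has a finite orbit. Choose $q$ such that $S$, $S_\tau$, the point $\eta\in S(\bF[\![t]\!])$, and all points of $S_\tau$ over the orbit of $x$ are defined over $\bF_q$. By Hensel's lemma, $O$ lies in the compact set $S(\bF_q[\![t]\!])$.

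By Proposition \ref{prop:liouville}, $\lambda_Z$ is bounded on the closure of $O$ in this set. So the closure lies in $(\sL\smallsetminus Y)(\bF(\!(t)\!))$, where $z\mapsto v(u(z))$ is locally constant. By compactness, this function factors through the image $O_r$ of $O$ in $S(\bF_q[t]/t^r)$ for some $r$. The correspondence $\tau$ acts on the finite free module $\bZ^{O_r}$. Let $R_P$ be its characteristic polynomial. Then $v\bigl((R_P(\tau)u)(z)\bigr)=0$ for every $z\in O$. This proves Theorem \ref{thm:local} in this case.

\subsection{All other places}
Suppose now that $P$ is a place of bad reduction, or that the reduction $x$ has an infinite orbit. We will show that $R_P=T-\delta$ works.

Let $\wt S^{\an}$ be the inverse limit of the Berkovich spaces of the finite levels of $\wt S$. It is locally compact, and second countable because $\bF$ is countable. The group $G^+$ acts continuously on it. Let $\mu_n$ be the image of $m_n$ under $\gamma\mapsto\wt\eta\gamma\in\wt S^{\an}$. The set $\{\lambda_D\leq1\}$ is compact, so the sequence $\mu_n$ is tight by Proposition \ref{prop:cusp}.

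\begin{proposition}\label{prop:fixed}
Let $\mu$ be a weak limit of a subsequence of the $\mu_n$. Then $\mu$-almost every point of $\wt S^{\an}$ is fixed by $G^+$.
\end{proposition}
\begin{proof}
By \eqref{eq:walk}, $\mu$ is stationary: $\mu*m_1=\mu$. By Proposition \ref{prop:cusp}, $\lambda_D=0$ almost everywhere. So almost every $\xi$ has a center $c(\xi)\in\wt S$.

\emph{Step 1: the center has big monodromy.} Let $\alpha$ be the distribution of the image of $c(\xi)$ in $|S|$. It is stationary for the chain $\pi$. Let $s$ be a point with $\alpha(s)>0$. By Lemma \ref{lem:markov} its orbit is finite, and the closure $T_s\subset S$ of this orbit is $\tau$-stable. By Lemma \ref{lem:stable}(a), the components of $T_s$ either all have big monodromy or all have finite monodromy.

Suppose that the monodromy is finite. Then it is finite on the normalization of $T_s$, and hence on every subvariety of $T_s$. By the N\'eron--Ogg--Shafarevich criterion, $T_s$ is closed in $\overline S$. The open set $\{\lambda_{T_s}>0\}$ has positive $\mu$-measure, so it meets $O$. Thus $P$ is a place of good reduction, and the orbit of $x$ lies in $T_s$. The closure of this orbit in the leaf of $x$ has finite monodromy, so it is finite by Lemma \ref{lem:mon}(b). This contradicts our assumption on $P$.

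\emph{Step 2: the valuation is fixed.} Let $\mathcal B$ be the set of pairs $(c,\mathfrak a)$, where $c\in\wt S$ has an open stabilizer in $G^+$ and $\mathfrak a$ is an ideal of $\cO_{\wt S,c}$. There are finitely many such $c$ over each point of $|S|$. The ring $\cO_{\wt S,c}$ is countable. It is Noetherian, since its strict henselization is that of a local ring of $S$. So $\mathcal B$ is a countable $G^+$-set with open stabilizers.

For rational $r>0$, send $\xi$ to the pair formed by $c(\xi)$ and the ideal $\{f:v_\xi(f)\geq r\}$. By Step 1, this is an equivariant Borel map to $\mathcal B$, defined almost everywhere. The image of $\mu$ is a stationary probability measure on $\mathcal B$. In a $G^+$-orbit of positive measure, the atoms of largest mass form a finite set. By stationarity this set is $\Sigma$-stable, so it is the whole orbit. Since $G^+$ has no proper subgroup of finite index, the orbit is a single point. Finally, $\xi$ is determined by its images for all $r$.
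\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:local}]
Let $w=(\tau-\delta)u$, which is a unit on $\sL\smallsetminus\tau Y$. Apply Proposition \ref{prop:liouville} to $\tau Y$, obtaining $Z$ and $c$. All the $\mu_n$ are carried by the closed set $B$ of points of $\wt S^{\an}$ which lie over $\overline\sL^{\an}$ and satisfy $\lambda_Z\leq c(1+\lambda_D)$. The function $\varphi(\xi)=|v_\xi(w)|$ is continuous on $B$. By \eqref{eq:null} it satisfies $\varphi\leq c'(1+\lambda_D)$ there, for some $c'$. Hence
\[
\int\varphi\,d\mu_n\leq\int\min\{\varphi,c'\}\,d\mu_n+c'\int\lambda_D\,d\mu_n .
\]
The last term tends to $0$ by Proposition \ref{prop:cusp}. If $\xi\in B$ is fixed by $G^+$, then
\[
v_\xi(\tau u)=\sum_{\gamma\in\Sigma/K}v_{\xi\gamma}(u)=\delta\,v_\xi(u),
\]
so $\varphi(\xi)=0$. By Proposition \ref{prop:fixed}, the first term on the right tends to $0$ along every weakly convergent subsequence. By tightness it tends to $0$.
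\end{proof}

\section{The algebraization theorem}\label{sec:alg}

It remains to prove Theorem \ref{thm:alg}.

\subsection{Crystalline monodromy and rigidity}
For $y\in\sL(\bF)$, let $G_y$ be the group fixing the tensors in the rational Dieudonn\'e module of $\cA_y$. Let $\nu_y$ be the slope cocharacter, and $U_y$ the unipotent radical of the stabilizer in $G_y$ of the slope filtration. Since $\dim\sL>0$, we have $U_y\neq1$. For a formal arc $a$, write $\Mon(a)$ for the monodromy group of the pullback of the Dieudonn\'e isocrystal along $a$. Monodromy groups can only shrink under pullback. We use the following two results.

\begin{theorem}[{\cite[Thm.~1.1.1]{DA23}, \cite[Thm.~II]{DvH}}]\label{thm:parabolic}
Consider an abelian scheme with constant Newton polygon over a smooth connected variety $V/\bF$, and a point $x\in V(\bF)$. The monodromy group of its convergent Dieudonn\'e isocrystal is the parabolic subgroup of the overconvergent monodromy group which stabilizes the slope filtration. The monodromy group over $V^{/x}$ is the unipotent radical of this parabolic.
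\end{theorem}

\begin{theorem}[Chai--Oort, D'Addezio--van Hoften]\label{thm:rigid}
Let $\Gamma\subset\Aut(\bX_y)$ be a closed subgroup such that $\Lie U_y$ has no nonzero subquotient on which $\Lie\Gamma$ acts trivially. Let $Z\subsetneq\Spec\widehat\cO_{\sL,y}$ be a $\Gamma$-stable closed subset. Then $\dim\Mon(a)<\dim U_y$ for every formal arc $a$ in $Z$ centered at $y$.
\end{theorem}

This combines two statements, both recalled in the introduction of \cite{DvH}. An irreducible component of $Z$ containing $a$ is stable under an open subgroup of $\Gamma$. By the rigidity theorem \cite[Thm.~5.1]{CO22} (see also \cite{Cha24}), it is the Tate-linear subvariety attached to a Frobenius-stable subalgebra $\mathfrak b\subsetneq\Lie U_y$. By \cite{DvH}, the Lie algebra of the monodromy group over this subvariety embeds in $\mathfrak b$. One may assume here that $\bX_y$ is completely slope divisible. Indeed, an isogeny identifies the formal neighborhoods of two leaves up to a universal homeomorphism, equivariantly for an open subgroup of $\Gamma$ and compatibly with isocrystals.

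\subsection{Proof of Theorem \ref{thm:alg}}
The image $\overline W$ of $W_Y$ in $C\times\sL$ is closed, since $\cI$ is integral over $C\times\sL$. Let $V$ be a smooth dense open subset of an irreducible component of $\overline W$, disjoint from the other components. Some point of $W_Y$ lies over the generic point of $V$. Its closure in $\cI|_V$ is a connected component $V'$ of this profinite \'etale cover, and $V'\subset W_Y$.

\subsubsection*{Step 1: arcs stay in $V$}
Let $s=(x,y,\phi)\in V'(\bF)$. The isomorphism $\phi_\eps$ preserves the tensors, because they are horizontal. So $(x_\eps,y_\eps,\phi_\eps)$ is a point of $\cI$ over the perfection of $\bF(\!(\eps)\!)$. Its own arc is obtained by the substitution $\eps\mapsto\eps+\eps'$, so it lies in $Y$. Hence the generic point of the arc $a=(x_\eps,y_\eps)$ lies in $\overline W$, and $a$ factors through $V$. In particular $V$ dominates $C$.

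\subsubsection*{Step 2: the second projection $V\to\sL$ has big monodromy}
The arc $x_\eps$ is an isomorphism onto $C^{/x}$. By Lemma \ref{lem:mon}(a) and Theorem \ref{thm:parabolic}, $\Mon(x_\eps)=U_x$. Identify $G_x$ with $G_y$ by $\phi$. Because of the isomorphism $\phi_\eps$, we have
\begin{equation}\label{eq:arcmon}
\Mon(y_\eps)=U_y,\qquad\Mon(a)=\text{the diagonal of }U_y\times U_y .
\end{equation}
So the connected overconvergent monodromy group of the second projection contains $U_y$. This group is semisimple and normalized by $\nu_y$, so opposite weight spaces of its Lie algebra have equal dimension. It therefore contains the opposite group $U_y^-$ as well. Now $U_y$ and $U_y^-$ generate the product of those simple factors of $G_y^{\der}$ on which $\nu_y$ is non-trivial. We conclude by Lemma \ref{lem:mon}(a).

\subsubsection*{Step 3: $V$ is a curve}
Suppose that $\dim V\geq2$. By Step 2 and Lemma \ref{lem:mon}(c), some closed fiber of $V\to C$ contains a smooth connected subvariety $\{x\}\times V_x$ such that $V_x\subset\sL$ has big monodromy. Choose $y\in V_x(\bF)$ and a point $(x,y,\phi)\in V'(\bF)$. Let $\Gamma\subset\Aut(\bX_y)$ be the monodromy group of the Igusa torsor over $V_x$.

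The Zariski closure of $\Gamma$ is the monodromy group of the graded isocrystal of the slope filtration (\cite{Cre}; see \cite{vHX} for Igusa torsors). By Theorem \ref{thm:parabolic}, it contains the centralizer of $\nu_y$ in $G_y^{\der}$. This centralizer contains a cocharacter all of whose weights on $\Lie U_y$ are nonzero. So $\Gamma$ satisfies the hypothesis of Theorem \ref{thm:rigid}.

For $\sigma\in\Gamma$, the point $(x,y,\sigma\phi)$ lies in $V'\subset W_Y$. Thus $\sigma_*y_\eps$ lies in $Y$. The closure of the union of these arcs in $\Spec\widehat\cO_{\sL,y}$ is $\Gamma$-stable, and it is a proper subset because $Y\neq\sL$. By Theorem \ref{thm:rigid}, $\dim\Mon(y_\eps)<\dim U_y$. This contradicts \eqref{eq:arcmon}.

\subsubsection*{Step 4: the isogeny}
Since $V$ is a smooth curve, the arc $a$ is an isomorphism onto $V^{/(x,y)}$. Let $G_\sigma$ be a geometrically simple factor of $G_y^{\ad}$ in which the image $U_\sigma$ of $U_y$ is non-trivial. Let $M_\sigma\subset G_\sigma\times G_\sigma$ be the image of the connected overconvergent monodromy group of the product of the two abelian schemes on $V$. It surjects onto both factors. By Theorem \ref{thm:parabolic} and \eqref{eq:arcmon}, the unipotent radical of its slope parabolic is the diagonal of $U_\sigma\times U_\sigma$. So $M_\sigma\neq G_\sigma\times G_\sigma$. By Goursat's lemma, $M_\sigma$ is the graph of an automorphism which is the identity on $U_\sigma$.

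This automorphism fixes the image of $\nu_y$, because $(\nu_y,\nu_y)$ normalizes $M_\sigma$. So it preserves $\Lie U_\sigma^-$, and it is the identity there by duality under the Killing form. Hence it is the identity, and $M_\sigma$ is the diagonal.

Choose a model $V_0$ of $V$ over a finite field over which $(x,y)$ is rational. The image of the arithmetic monodromy group normalizes the diagonal, so it lies in the diagonal. Hence, at every closed point $(x',y')$ of $V_0$, the elements $\Fr_{x'}$ and $\Fr_{y'}$ of $G(\bQ)$ have conjugate images in $G_\sigma$. Since the Galois group of $\bQ$ permutes the factors transitively, their images in $G^{\ad}$ are geometrically conjugate. Their images in $G/G^{\der}$ are equal, because the geometric monodromy of $S$ lies in $G^{\der}$. So $\Fr_{x'}^e$ and $\Fr_{y'}^e$ are geometrically conjugate in $G$, where $e$ is the order of the center of $G^{\der}$.

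Let $\rho_1,\rho_2$ be the representations of $\pi_1(V_0)$ on the two rational $\ell$-adic Tate modules. By the Chebotarev density theorem, $\rho_1$ and $\rho_2$ have the same trace on all $e$th powers. In a compact $\ell$-adic Lie group the $e$th powers contain an open subgroup. So the traces agree on an open subgroup of $\pi_1(V_0)$. By Zarhin's semisimplicity and isogeny theorems \cite{Zar}, the two abelian varieties are isogenous over a finite extension of the function field of $V_0$. This completes the proof. \qed

\appendix
\section{Index of notations}

\begin{center}
\begin{tabular}{c|c|l}
notation & appearance & meaning\\ \hline
$S,\ \wt S$ & \S\S\ref{sub:setup}, \ref{sub:hecke} & a component of $\shS$ and its $\ell$-adic tower\\
$G^+,\ K$ & \S\ref{sub:hecke} & the group acting on $\wt S$, and the Galois group of $\wt S/S$\\
$\tau,\ \delta,\ m_n$ & \S\ref{sub:hecke} & Hecke correspondence, its degree, its random walk\\
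$\sL,\ C,\ \eta$ & Setup \ref{setup} & component of a leaf, the curve, its generic point\\
$O,\ z_\gamma$ & Setup \ref{setup} & the Hecke orbit of $\eta$ and its points\\
$\cI,\ W_Y$ & \S\ref{sub:arcs} & triples $(x,y,\phi)$, and those whose arc lies in $Y$\\
$h_n$ & \S\ref{sub:heights} & average height over $\tau^n(\eta)$\\
$D,\ \lambda_Z$ & \S\ref{sec:localheights} & toroidal boundary, local height of $Z$\\
\end{tabular}
\end{center}

\end{document}
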